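\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremMAIN*}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}

\title[Sasaki--Einstein metrics on exotic connected sums]{Sasaki--Einstein metrics on standard and exotic connected sums of $S^{n-1}\times S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

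\begin{abstract}
Let $n\geq 3$, and let $M$ be a closed $(n-2)$-connected $(2n-1)$-manifold that has torsion-free homology and bounds a parallelizable manifold. We prove that $M$ carries a Sasaki--Einstein metric if and only if $n$ is odd or $b_{n-1}(M)$ is even, and that it then carries infinitely many. In particular, this applies to $\Sigma\#(S^3\times S^4)^{\#2m}$ for every $m$ and every homotopy $7$-sphere $\Sigma$.
\end{abstract}

\maketitle

\section{Introduction}

A Sasakian manifold is a Riemannian manifold $(M,g)$ of odd dimension $2n-1$ whose metric cone is K\"ahler. It is Sasaki--Einstein when $g$ is also an Einstein metric, and then $\mathrm{Ric}_g=(2n-2)g$. Many examples are links of hypersurface singularities. Such a link is $(n-2)$-connected and bounds a parallelizable manifold.

For $n\geq 3$, the closed oriented $(2n-1)$-manifolds that have these two properties and torsion-free homology are known by the work of Wall and Durfee (\cite{Wa62}, \cite{Du71}). Put
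\[
M_k:=(S^{n-1}\times S^n)^{\#k},\qquad M_0:=S^{2n-1}.
\]
Let $bP_{2n}$ be the group of homotopy $(2n-1)$-spheres that bound parallelizable manifolds, and let $T$ be the unit tangent bundle of $S^n$. The manifolds in question are
\begin{equation}\label{eq:list}
\Sigma\#M_k\quad(\Sigma\in bP_{2n},\ k\geq 0)\qquad\text{and, for odd $n$,}\qquad T\#M_{k-1}\quad(k\geq 1).
\end{equation}
Here $k$ is the Betti number $b_{n-1}$.

For $n=3$, all of them admit Sasaki--Einstein metrics (\cite{Ko07}), and indeed infinitely many families (\cite{CS19}). The case $k=0$ was studied by Boyer, Galicki and Koll\'ar (\cite{BGK05}) and settled by Liu, Sano and Tasin.

\begin{theorem}[{\cite[Theorem~1.1 and its proof]{LST25}}]\label{theorem:LST}
For $n\geq 3$, every $\Sigma\in bP_{2n}$ admits a sequence of quasi-regular Sasaki--Einstein metrics whose volumes tend to zero.
\end{theorem}

For $n\geq 4$ and $k>0$, Boyer and Galicki found Sasakian metrics of positive Ricci curvature on some of the manifolds \eqref{eq:list} (\cite[Theorems~1 and~2]{BG06}). For Einstein metrics, Jeong, Kim, Park and Won recently obtained the following result in dimension~$7$.

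\begin{theorem}[{\cite[Main Theorem]{JKPW}}]\label{theorem:JKPW}
For each $m\geq 1$, at least one smooth structure on $(S^3\times S^4)^{\#2m}$ supports a Sasaki--Einstein metric.
\end{theorem}

Their second question, left open in \cite{JKPW}, asks whether the homotopy $7$-sphere summand can be prescribed. The same can be asked of the whole list \eqref{eq:list}, subject to the following classical restriction.

\begin{theorem}[\cite{Fu66}, \cite{BG67}]\label{theorem:ob}
A closed Sasakian manifold of dimension $2n-1$ has even Betti number $b_p$ for each odd $p\leq n-1$.
\end{theorem}

We show that there is no other restriction, in any dimension.

\begin{theoremMAIN*}
Let $n\geq 3$, and let $M$ be a closed $(n-2)$-connected $(2n-1)$-manifold that has torsion-free homology and bounds a parallelizable manifold. The following are equivalent:
\begin{enumerate}
\item $M$ admits a Sasakian structure;
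\item $n$ is odd or $b_{n-1}(M)$ is even;
\item $M$ admits a sequence of quasi-regular Sasaki--Einstein metrics whose volumes tend to zero.
\end{enumerate}
\end{theoremMAIN*}

By \cite[12.52]{Be87}, condition (3) implies that the moduli space of Einstein metrics on $M$ has infinitely many connected components. The case $n=4$ answers the question of \cite{JKPW}. For even $n$ we also obtain a classification in which $M$ is not assumed to bound a parallelizable manifold.

\begin{corollary}\label{corollary:classification}
Let $n\geq 4$ be even. Up to homeomorphism, the closed $(n-2)$-connected Sasaki--Einstein $(2n-1)$-manifolds with torsion-free homology are exactly the manifolds $M_{2m}$ with $m\geq 0$. In dimensions $7$ and $11$ they are, up to diffeomorphism, exactly the manifolds $\Sigma\#M_{2m}$, where $m\geq 0$ and $\Sigma$ is an arbitrary homotopy sphere.
\end{corollary}

The Main Theorem fails if torsion is allowed, already for $n=3$ (\cite{Ko05}). It also fails without the bounding hypothesis, since some homotopy $9$-spheres have no metric of positive scalar curvature (\cite{Hi74}). We make no existence claim for $\Sigma\#M_k$ with $\Sigma\notin bP_{2n}$.

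In the proof we first choose polynomials with suitable topological invariants, disregarding K-stability. We then let their exponents grow linearly in a parameter. The diffeomorphism type of the link can be controlled when the parameter is sufficiently divisible, and a convexity argument gives K-polystability when it is large. The idea of carrying a signature into the stable range by quasi-polynomiality is due to Liu, Sano and Tasin, who used it for a family of Brieskorn spheres (\cite[\S~3.2]{LST25}).

\section{Links of sums of plane curve singularities}\label{section:links}

This section introduces the singularities that will realize the manifolds \eqref{eq:list}.

Let $f$ be a quasi-homogeneous polynomial in $n+1$ variables, of degree $d$ for positive weights $w_0,\ldots,w_n$, with an isolated critical point at the origin. We call the numbers $q_i=w_i/d$ its normalized weights. Put $\widehat{X}=\{f=0\}\subset\C^{n+1}$. The link $L(f)=\widehat{X}\cap S^{2n+1}$ is an $(n-2)$-connected $(2n-1)$-manifold. It is the boundary of the Milnor fiber $W(f)$, which is parallelizable and $(n-1)$-connected (\cite{M68}).

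Write a positive integer $m$ as
\[
m=g+\epsilon,\qquad g\text{ odd},\quad \epsilon\in\{0,1\}.
\]
For coprime positive integers $a$ and $b$, we call
\begin{equation}\label{eq:block}
G[m;a,b]:=yz^{\epsilon}\left(y^{ga}+z^{gb}\right)
\end{equation}
a \emph{block of type $m$}. With $\mathrm{wt}(y)=b$ and $\mathrm{wt}(z)=a$, its degree is
\[
d=gab+b+\epsilon a.
\]
It defines a reduced plane curve with $m+1$ branches: the line $y=0$, the $g$ curves $y^a=\zeta z^b$ with $\zeta^g=-1$, and, when $\epsilon=1$, the line $z=0$. For a prime $p$, the block $G[1;p-1,1]=y(y^{p-1}+z)$ is a node of degree $p$.

Now fix $n\geq 3$ and put
\[
\begin{array}{lll}
r=1, & F=x_0^2+x_1^2 & \text{if $n$ is odd},\\
r=2, & F=x_0^2+x_1^3+x_2^6 & \text{if $n$ is even}.
\end{array}
\]
Let $l=(n-r)/2$. We consider the polynomials in $n+1$ variables
\begin{equation}\label{eq:f}
f=F+G_1(y_1,z_1)+\cdots+G_l(y_l,z_l),
\end{equation}
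where $G_1$ is a block of type $m$ and $G_2,\ldots,G_l$ are blocks of type $1$. The data of $G_i$ are denoted by $g_i,\epsilon_i,a_i,b_i,d_i$. We say that $f$ is \emph{admissible of type $m$} if $d_1,\ldots,d_l$ are pairwise coprime and, when $n$ is even, also prime to $6$. For $n=3$ these polynomials belong to the families studied in \cite{CS19}. The summand $x_0^2+x_1^3+x_2^6$ also occurs in the Brieskorn--Pham family of \cite{JKPW}.

A statement holds for \emph{sufficiently divisible} $t$ if it holds for all positive multiples $t$ of some positive integer.

\begin{lemma}\label{lemma:stretch}
Given finitely many blocks $G_i$, there are positive integers $a_i'$ and $b_i'$ such that the polynomials
\[
a_i(t)=a_i+a_i't,\qquad b_i(t)=b_i+b_i't,\qquad d_i(t)=g_ia_i(t)b_i(t)+b_i(t)+\epsilon_ia_i(t)
\]
have the following properties.
\begin{enumerate}
\item In the list of all the numbers $g_ia_i'$ and $g_ib_i'$, the ratio of any two is less than $\frac{n}{2l}$.
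\item Both roots of each $d_i(t)$ are negative rational numbers.
\item For sufficiently divisible $t$, we have $\gcd(a_i(t),b_i(t))=1$ for all $i$, and $\gcd(d_i(t),d_j(t))=1$ for all $i\neq j$ with $\gcd(d_i,d_j)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $a_i'$ and $b_i'$ in $\Q_{>0}$. Dropping the index and putting $A=ga+1$ and $B=gb+\epsilon$, we have
\[
g\,d(t)=(A+ga't)(B+gb't)-\epsilon.
\]
If $\epsilon=0$, the roots are rational. If $\epsilon=1$, they are rational whenever
\[
\frac{a'}{b'}=\frac{A-\xi}{B-\xi^{-1}}\qquad\text{for some }\xi\in\Q\cap(B^{-1},A),
\]
because the two factors then take the values $\xi$ and $\xi^{-1}$ at the same rational $t$. These ratios are dense in $\R_{>0}$. Real roots are negative, since $d(t)$ has positive coefficients.

Thus we can achieve (2) with all $g_ia_i'$ and $g_ib_i'$ arbitrarily close to $1$ and with $a_i'/b_i'\neq a_i/b_i$. As $n>2l$, this gives (1). Multiplying the pairs $(a_i',b_i')$ by suitable rational numbers close to $1$, we arrange that no two of the $d_i(t)$ share a root. Finally we multiply all the pairs by a common denominator.

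For (3), let $P_1,P_2\in\Z[t]$ have no common root, and suppose that $P_1(0)$ and $P_2(0)$ are coprime. The ideal $(P_1,P_2)$ contains a positive integer $R$. If $R$ divides $t$, then a common divisor of $P_1(t)$ and $P_2(t)$ divides $R$, hence $t$, hence $P_1(0)$ and $P_2(0)$. So $P_1(t)$ and $P_2(t)$ are coprime.
\end{proof}

Let $f$ be admissible, and choose $a_i',b_i'$ satisfying (1)--(3) for its blocks. Replacing $(a_i,b_i)$ by $(a_i(t),b_i(t))$ gives polynomials $f_t$ with $f_0=f$. We call this family a \emph{stretching} of $f$. For sufficiently divisible $t$, the polynomial $f_t$ is admissible of the same type as $f$.

\section{Topology of the links}\label{section:topology}

In this section we compute the homology of our links and treat their diffeomorphism types for odd $n$. We begin with the classification behind \eqref{eq:list}.

If a closed $(n-2)$-connected $(2n-1)$-manifold bounds a parallelizable manifold $W$, then surgery makes $W$ $(n-1)$-connected. For odd $n\neq 3,7$, the normal bundles of embedded $n$-spheres define a quadratic refinement $\psi\colon\HH_n(W,\Z)\to\Z/2$ of the intersection form.

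\begin{theorem}[{\cite{Wa62}, \cite{Du71}; see also \cite[\S\S~1--2]{BG06}}]\label{theorem:Wall}
Let $n\geq 3$, and let $W$ be a compact $(n-1)$-connected parallelizable $2n$-manifold whose boundary $M$ is $(n-2)$-connected with $\HH_{n-1}(M,\Z)\cong\Z^k$.
\begin{enumerate}
\item If $n$ is even, then $M\cong\Sigma\#M_k$, where $\Sigma$ is $\sigma(W)/8$ times the Milnor generator of $bP_{2n}$ and $\sigma$ denotes the signature.
\item If $n=3$ or $7$, then $M\cong M_k$.
\item Let $n\neq 3,7$ be odd. If $\psi$ is nonzero on the radical of the intersection form, then $M\cong T\#M_{k-1}$. Otherwise $\psi$ has an Arf invariant, and $M$ is $M_k$ or $\Sigma_K\#M_k$ according as this invariant is $0$ or $1$. Here $\Sigma_K$ is the Kervaire sphere.
\end{enumerate}
\end{theorem}

Indeed, the intersection form has torsion-free cokernel, so it is the sum of a unimodular form and a zero form of rank $k$. By \cite{Wa62}, the handlebody $W$ splits accordingly into a handlebody bounded by a homotopy sphere and $k$ stably trivial disc bundles over $S^n$ with zero Euler number. The homotopy sphere is identified by \cite{KM63}. If $\psi$ is nonzero on the radical, the splitting can be chosen so that the Arf invariant vanishes and exactly one disc bundle is nontrivial.

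Next let $f$ be a quasi-homogeneous polynomial of degree $d$ in $\nu\geq 2$ variables with an isolated critical point. The lattice $\Lambda(f)=\HH_{\nu-1}(W(f),\Z)$ carries the monodromy $h$, with $h^d=1$, and the Seifert form $\theta$, which is unimodular and $h$-invariant. We use the following standard facts.
\begin{itemize}
\item The radical of the intersection form is $R(f):=\ker(h-1)$, and $\widetilde{\HH}_{\nu-2}(L(f),\Z)\cong\coker(h-1)$ (\cite{M68}).
\item If $\nu$ is even, the intersection form is $\pm(\theta-\theta^{\top})$ and $\theta^{-1}\theta^{\top}=h^{\pm1}$, the signs depending on conventions. When $\psi$ is defined, $\psi(x)\equiv\theta(x,x)\pmod 2$ (\cite{Le66}, \cite{DK75}).
\item For a sum of polynomials in disjoint sets of variables, $\Lambda$, $h$ and, up to sign, $\theta$ are the tensor products of those of the summands (\cite{ST71}, \cite{Sa74}).
\end{itemize}
For a block, the formula of Milnor and Orlik (\cite{MO70}) gives the characteristic polynomial of $h$ as
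\begin{equation}\label{eq:char}
\Delta(x)=\frac{(x-1)(x^d-1)^g}{(x^{ga+1}-1)^{1-\epsilon}}.
\end{equation}

\begin{proposition}\label{proposition:homology}
Let $f$ be admissible of type $m$. Then $\HH_{n-1}(L(f),\Z)$ is free, of rank $m$ for odd $n$ and of rank $2m$ for even $n$. Moreover,
\[
R(f)=R(F)\otimes R(G_1)\otimes\cdots\otimes R(G_l).
\]
\end{proposition}

\begin{proof}
For odd $n$, we have $\Lambda(F)=\Z$ with trivial monodromy. For even $n$, the monodromy of $F$ has order dividing $6$. In that case $L(F)$ is the circle bundle of degree $-1$ over an elliptic curve, so $\HH_1(L(F),\Z)=\Z^2$.

In both cases the monodromies of $F,G_1,\ldots,G_l$ have pairwise coprime orders. The cyclic group generated by their tensor product therefore contains each of them, acting on its own factor. Hence its invariants and coinvariants are the tensor products of the invariants and of the coinvariants of the factors. The link of a block of type $m$ has $m+1$ components, so its group of coinvariants is $\Z^m$.
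\end{proof}

\begin{proposition}\label{proposition:odd}
Let $n$ be odd and $m\geq 1$.
\begin{enumerate}
\item There is a stretching $f_t$ of an admissible polynomial such that $L(f_t)\cong T\#M_{m-1}$ for sufficiently divisible $t$.
\item If $n\neq 3,7$, there are stretchings $f_t$ and $\tilde f_t$ of admissible polynomials such that, for sufficiently divisible $t$, one of $L(f_t)$ and $L(\tilde f_t)$ is $M_m$ and the other is $\Sigma_K\#M_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a block $G$, the group $R(G)$ is generated by the boundary circles $K_0,\ldots,K_m$ of the Milnor fiber, with the single relation $\sum K_i=0$. For $i\neq j$, the number $\theta(K_i,K_j)$ is, up to sign, the intersection multiplicity of the two branches. Two branches of the form $y^a=\zeta z^b$ meet with multiplicity $ab$. Each of them meets $y=0$ with multiplicity $b$ and $z=0$ with multiplicity $a$, and the two axes meet with multiplicity~$1$. Also $\theta(K_i,K_i)=-\sum_{j\neq i}\theta(K_i,K_j)$. In particular,
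\begin{equation}\label{eq:parity}
\theta|_{R(G)}\bmod 2\ \text{ depends only on $m$ and the parities of $a$ and $b$.}
\end{equation}
Modulo $2$, the value $\theta(K,K)$ is $gb+\epsilon$ for the branch $y=0$, and it is $ga+1$ for the branch $z=0$ when $\epsilon=1$. Thus, for a block of type $1$, the group $R(G)$ has a generator $K$ with $\theta(K,K)\equiv b$.

(1) Take $G_1=G[m;8,1]$ and $G_i=G[1;p_i-1,1]$ for $i\geq 2$, with distinct large primes $p_i$. Take any stretching. If $n=3$ or $7$, then $T=S^{n-1}\times S^n$, and Proposition~\ref{proposition:homology} and Theorem~\ref{theorem:Wall}(2) apply. Otherwise, note that for even $t$ the number $a_1(t)$ is even and all $b_i(t)$ are odd. So every tensor factor of $R(f_t)$ contains an element $x$ with $\theta(x,x)$ odd. Hence $\psi$ is nonzero on $R(f_t)$, and Theorem~\ref{theorem:Wall}(3) applies.

(2) Now $l\geq 2$. Take
\[
G_1=G[m;8,1],\quad \widetilde{G}_1=G[m;8,5],\quad G_2=G[1;1,2],\quad G_i=G[1;p_i-1,1]\ \ (i\geq 3),
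\]
with distinct large primes $p_i$. The first two blocks have odd degree and $d_2=4$. Therefore, with $P=F+G_2+\cdots+G_l$, both $f=G_1+P$ and $\tilde f=\widetilde{G}_1+P$ are admissible. Applying Lemma~\ref{lemma:stretch} to all $l+1$ blocks, we get stretchings $f_t$ and $\tilde f_t$ with a common summand $P_t$.

Fix a sufficiently divisible $t$ with $8\mid t$. Since $b_2(t)$ is even, $\psi$ vanishes on $R(f_t)$ and on $R(\tilde f_t)$. It remains to show that the two Arf invariants differ.

Since $a_2(t)$ is odd, \eqref{eq:char} shows that $-1$ is not an eigenvalue of the monodromy of the second block. The degrees of the blocks in $P_t$ are pairwise coprime, and only $d_2(t)$ is even. Hence $1$ is a simple eigenvalue of the monodromy of $P_t$, and $-1$ is not an eigenvalue.

Let $G=G[m;a,b]$ be the first block of $f_t$ or of $\tilde f_t$. Then $8\mid a$, and $b\equiv 1$ or $5\pmod 8$, respectively. We extend scalars to the localization $\Z_{(2)}$. Since the degree $d$ of $G$ is odd,
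\[
\Lambda(G)=R(G)\oplus U,\qquad U=(h-1)\Lambda(G).
\]
The summands are orthogonal on both sides for $\theta$, because $\theta$ is $h$-invariant. We obtain an orthogonal decomposition
\[
\Lambda(G+P_t)=\bigl(R(G)\otimes\Lambda(P_t)\bigr)\oplus\bigl(U\otimes\Lambda(P_t)\bigr).
\]
By \eqref{eq:parity}, the first summand contributes equally to the two Arf invariants.

Let $V$ be a matrix of $\theta$ on the second summand. Then $\det V$ is a unit of $\Z_{(2)}$, and
\[
\det(V\mp V^{\top})=\det V\cdot\prod_{\zeta,\eta}(1\mp\zeta\eta).
\]
Here $\zeta$ runs over the eigenvalues other than $1$ for $G$, and $\eta$ runs over all eigenvalues for $P_t$, both with multiplicity. Recall that $1-\xi$ is an algebraic unit if the order of the root of unity $\xi$ has two distinct prime factors. This applies to every $\xi=-\zeta\eta$, and to $\xi=\zeta\eta$ when $\eta\neq 1$. Both products are rational, so \eqref{eq:char} gives
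\[
\prod_{\zeta,\eta}(1+\zeta\eta)=\pm1,\qquad
\prod_{\zeta,\eta}(1-\zeta\eta)=\pm\prod_{\zeta}(1-\zeta)=\pm\frac{d^g}{(ga+1)^{1-\epsilon}}\equiv\pm b\pmod 8.
\]
Thus $\det(V-V^{\top})$ is a unit. It is the square of a Pfaffian, so it is $1$ modulo $8$. It follows that $\det(V+V^{\top})\equiv\pm b\pmod 8$.

The Arf invariant of $x\mapsto x^{\top}Vx$ vanishes exactly when $\det(V+V^{\top})\equiv\pm1\pmod 8$. This is Levine's criterion (\cite{Le66}). Over $\Z_{(2)}$ it follows by splitting $V+V^{\top}$ into forms $\left(\begin{smallmatrix}2u&w\\ w&2v\end{smallmatrix}\right)$ with $w$ a unit, each of which has Arf invariant $uv$. So the second summand contributes $0$ for $f_t$ and $1$ for $\tilde f_t$.
\end{proof}

\section{Signatures of the Milnor fibers}\label{section:signature}

In this section $n$ is even, and we realize every element of $bP_{2n}$. We write $\sigma(f)$ for $\sigma(W(f))$.

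The spectrum $\Sp(f)$ of a quasi-homogeneous isolated singularity is the finite multiset of rational numbers defined by
\begin{equation}\label{eq:spectrum}
\sum_{\alpha\in\Sp(f)}s^{\alpha}=\prod_i\frac{s^{q_i}-s}{1-s^{q_i}}.
\end{equation}
Its cardinality is the Milnor number $\mu=\prod(q_i^{-1}-1)$. For an odd number of variables, Steenbrink's theorem (\cite{St77}) states that
\begin{equation}\label{eq:Steenbrink}
\sigma(f)=\sum_{\alpha\in\Sp(f)}\sgn\sin(\pi\alpha).
\end{equation}

Let $G=G[m;a,b]$ be a block. By \eqref{eq:spectrum}, its spectrum lies in $(0,2)$ and is symmetric about $1$. Expanding the right side of \eqref{eq:spectrum}, we see that the part in $(0,1]$ consists of the numbers
\begin{equation}\label{eq:low}
\frac{ib+ja}{d}\leq 1,\qquad (i,j)\in\Z_{>0}^2.
\end{equation}
In particular, $1$ occurs $m$ times.

We first compute the signatures of a two-parameter family in five variables. Put $e(j)=0,5,4,3$ for $j\equiv 0,\pm1,\pm2,3\pmod 6$, respectively.

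\begin{lemma}\label{lemma:formula}
Let $v$ and $c$ be positive integers, and let $G=G[m;6v,6cv+1]$. Put $c_1=c+\epsilon$ and $c_2=c+m$. Then the degree of $G$ is prime to $6$, and
\[
\frac{\sigma(F+G)}{8}=m+15g^2cv^2+\rho v,\qquad\text{where }\
\rho=\frac{5c_2^2-e(c_2)}{2}-\frac{5c_1^2-e(c_1)}{2}.
\]
\end{lemma}

\begin{proof}
Put $a=6v$ and $b=ca+1$. Then $d\equiv 1\pmod 6$. The spectrum of $F$ consists of the numbers $1+x$ with
\[
x=0,\ \tfrac16,\ \tfrac13,\ \tfrac13,\ \tfrac12,\ \tfrac12,\ \tfrac23,\ \tfrac23,\ \tfrac56,\ 1.
\]
Set $s(x)=\sum_{\alpha\in\Sp(G)}\sgn\sin\pi(1+x+\alpha)$. Clearly $s(0)+s(1)=0$. For the other values of $x$, no $x+\alpha$ is an integer. If $N(x)$ counts the elements of $\Sp(G)$ below $x$, the symmetry of the spectrum gives
\[
s(x)=\mu-2N(x)-2N(1-x),\qquad \sigma(F+G)=2s(\tfrac16)+4s(\tfrac13)+2s(\tfrac12),
\]
where $\mu=g^2ab+gb+(2\epsilon-1)ga+\epsilon$ is the Milnor number of $G$.

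We compute $N(x)$ from \eqref{eq:low}. Note that $xa$ is an integer, and write $i=xga-u$. The inequality $ib+ja\leq xd$ becomes
\[
j\leq\frac{(u+x)b}{a}+x\epsilon=uc+\frac{u+xac_1+x}{a}.
\]
It has no solution $j\geq 1$ when $u<0$. Hence
\[
N(x)=\sum_{u=0}^{xga-1}\left(uc+\left\lfloor\frac{u+xac_1}{a}\right\rfloor\right)
=c\binom{xga}{2}+a\int_{xc_1}^{xc_2}\lfloor w\rfloor\,dw.
\]
Let $\omega(w)=\{w\}(1-\{w\})$, where $\{w\}$ is the fractional part. A primitive of $\lfloor w\rfloor$ is $\frac12(w^2-w+\omega(w))$. With $\Gamma=cg^2a^2+a(c_2^2-c_1^2)$, we get
\[
2N(x)=x^2\Gamma-xga(c+1)+a\bigl(\omega(xc_2)-\omega(xc_1)\bigr),\qquad \mu=\Gamma-ga(c+1)+m.
\]
Since $\omega$ is even and has period $1$, it follows that
\[
s(x)=m+2x(1-x)\Gamma-2a\bigl(\omega(xc_2)-\omega(xc_1)\bigr).
\]
Finally, $2\omega(j/6)+4\omega(j/3)+2\omega(j/2)=e(j)/3$ for every integer $j$. Therefore
\[
\sigma(F+G)=8m+\tfrac{10}{3}\Gamma-\tfrac{2}{3}a\bigl(e(c_2)-e(c_1)\bigr),
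\]
and we substitute $a=6v$.
\end{proof}

\begin{lemma}\label{lemma:residues}
Let $m\geq 1$, and let $N$ be a positive integer prime to $3$. As $f$ ranges over the admissible polynomials of type $m$, the integer $\sigma(f)/8$ takes every value modulo $N$.
\end{lemma}

\begin{proof}
Take $G_1$ as in Lemma~\ref{lemma:formula}, and $G_i=G[1;p_i-1,1]$ for $i\geq 2$ with distinct large primes $p_i$. The latter blocks have spectrum $\{1\}$, so $\sigma(f)=(-1)^{l-1}\sigma(F+G_1)$. It suffices to show that $\tau(v,c):=m+15g^2cv^2+\rho v$ attains any given residue $s$ modulo $N$.

Since $c_2-c_1=g$ is odd, exactly one of $c_1$ and $c_2$ is odd. We restrict $c$ to the even class modulo $6$ for which that one is divisible by $3$. The number $5j^2-e(j)$ is $2$ modulo $4$ for $j\equiv 3\pmod 6$, and $0$ modulo $4$ for even $j$. So $\rho$ is odd. Moreover,
\[
2\rho=5g(g+2c+2\epsilon)+e(c_1)-e(c_2),\qquad e(c_1)-e(c_2)\in\{\pm1,\pm3\}.
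\]
Thus no prime factor of $10g$ other than $3$ divides $\rho$. We also see that
\begin{equation}\label{eq:linear}
\tau(v,c)=m+5gv(3gv+1)c+\rho_0v,
\end{equation}
with an integer $\rho_0$ that does not depend on $c$ in our class.

Write $N=N_1N_2$, where every prime factor of $N_1$ divides $10g$ and $N_2$ is prime to $30g$. Choose $v_0$ with $3gv_0\equiv 1\pmod{N_2}$. For $v=v_0$, the coefficient of $c$ in \eqref{eq:linear} is a unit modulo $N_2$. So we can fix $c>0$ in our class with $\tau(v_0,c)\equiv s\pmod{N_2}$. Now
\[
\tau(v,c)-\tau(v',c)=(v-v')\bigl(\rho+15g^2c(v+v')\bigr).
\]
Every prime factor of $N_1$ divides $15g^2c$ and does not divide $\rho$. Hence $v\mapsto\tau(v,c)$ permutes $\Z/N_1$. The Chinese remainder theorem gives $v>0$ with $v\equiv v_0\pmod{N_2}$ and $\tau(v,c)\equiv s\pmod{N_1}$.
\end{proof}

To follow the signature along a stretching, we count lattice points. A \emph{quasi-polynomial} is a function $\Z^\nu\to\Q$ that is a polynomial on each coset of some subgroup of finite index. A \emph{rational polyhedral set} is a finite union of sets, each defined by finitely many affine equations and strict affine inequalities over $\Q$. Counts like the one below are known to be quasi-polynomial for large $t$ (\cite{CLS12}). We need the formula to hold down to $t=0$.

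\begin{lemma}\label{lemma:count}
Let $E(t)=C+tD$, where $C$ and $D$ are integer $\nu\times\nu$ matrices. Suppose that $\det E(t)$ has degree $\nu$ and that all its roots are negative rational numbers. Let $Q\subset\R^\nu$ be a bounded rational polyhedral set. Then there is a quasi-polynomial that equals $\#\bigl(E(t)Q\cap\Z^\nu\bigr)$ for all integers $t\geq 0$.
\end{lemma}

\begin{proof}
We have $E(t)Q=(tI+CD^{-1})DQ$, and the eigenvalues of $CD^{-1}$ are positive rational numbers. This matrix preserves a complete rational flag, so it is upper triangular in a suitable basis of $\Z^\nu$. It is therefore enough to prove the following claim. If $C$ is a rational upper triangular matrix with positive diagonal, $Q$ is a bounded rational polyhedral set, and $P$ is a quasi-polynomial on $\Z^{\nu+1}$, then
\[
\sum_{k\in(tI+C)Q\cap\Z^\nu}P(k,t)
\]
agrees with a quasi-polynomial for all integers $t\geq 0$. We use induction on $\nu$, the case $\nu=0$ being trivial.

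Write $k=(k_1,k')$ and $u=(u_1,u')$. The equation $k=(tI+C)u$ reads
\[
k_1=(t+\gamma)u_1+\ell(u'),\qquad k'=(tI+C')u',
\]
where $\gamma>0$, $\ell$ is a rational linear form, and $C'$ is again upper triangular with positive diagonal. For $t\geq 0$, the vector $u'$ is determined by $k'$. The set $Q$ is a finite disjoint union of graphs and bands
\[
\{u'\in Q',\ u_1=\phi(u')\},\qquad\{u'\in Q',\ \phi(u')<u_1<\chi(u')\}.
\]
Here $Q'$ is a bounded rational polyhedral set, and $\phi,\chi$ are rational affine functions with $\phi<\chi$ on $Q'$. We may assume that $Q$ is one such piece.

Put $K_\phi=(t+\gamma)\phi(u')+\ell(u')$, and define $K_\chi$ likewise. Choose a quasi-polynomial $\widetilde{P}$ with $\widetilde{P}(k_1,k',t)-\widetilde{P}(k_1-1,k',t)=P(k_1,k',t)$. For fixed $k'\in(tI+C')Q'$, the sum over $k_1$ equals
\begin{equation}\label{eq:telescope}
\widetilde{P}(\lfloor K_\phi\rfloor,k',t)-\widetilde{P}(\lceil K_\phi\rceil-1,k',t)
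\quad\text{or}\quad
\widetilde{P}(\lceil K_\chi\rceil-1,k',t)-\widetilde{P}(\lfloor K_\phi\rfloor,k',t)
\end{equation}
for a graph or a band, respectively. This holds for every $t\geq 0$, since $t+\gamma>0$ gives $K_\phi<K_\chi$.

Substituting $tu'=k'-C'u'$, we can write $K_\phi=\lambda(k',t)+\eta(u')$. Here $\lambda$ is a rational linear form, and $\eta$ is a rational affine function that does not involve $t$. Let $R$ be a common denominator of the coefficients of $\lambda$. Then
\[
\lfloor K_\phi\rfloor=\left\lfloor\lambda(k',t)+\frac{\lfloor R\eta(u')\rfloor}{R}\right\rfloor,\qquad
\lceil K_\phi\rceil=\left\lceil\lambda(k',t)+\frac{\lceil R\eta(u')\rceil}{R}\right\rceil.
\]
Being bounded, $Q'$ splits into finitely many rational polyhedral sets, independent of $t$, on which $\lfloor R\eta\rfloor$, $\lceil R\eta\rceil$ and their analogues for $\chi$ are constant. On each of them, \eqref{eq:telescope} is a quasi-polynomial in $(k',t)$. The induction hypothesis completes the proof.
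\end{proof}

\begin{proposition}\label{proposition:even}
Let $n$ be even, $m\geq 1$ and $\Sigma\in bP_{2n}$. There is a stretching $f_t$ of an admissible polynomial such that $L(f_t)\cong\Sigma\#M_{2m}$ for sufficiently divisible $t$.
\end{proposition}

\begin{proof}
Let $N=|bP_{2n}|$. Up to a power of $2$, it is $2^{n-1}-1$ times the numerator of $|B_n|/n$, where $B_2=\frac16$, $B_4=-\frac1{30},\ldots$ are the Bernoulli numbers (\cite[\S~7]{KM63}). The first factor is $1$ modulo $3$, and $3$ divides the denominator of $B_n$ by the von Staudt--Clausen theorem. So $N$ is prime to $3$. By Lemma~\ref{lemma:residues}, there is an admissible $f$ of type $m$ such that $\Sigma$ is $\sigma(f)/8$ times the Milnor generator. Let $f_t$ be any stretching of $f$. By Theorem~\ref{theorem:Wall}(1) and Proposition~\ref{proposition:homology}, it suffices to prove that
\begin{equation}\label{eq:congruence}
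\sigma(f_t)\equiv\sigma(f)\pmod{8N}
\end{equation}
for sufficiently divisible $t$.

For a block $G=G[m;a,b]$, put
\[
E=\begin{pmatrix}ga+1&1\\ \epsilon&gb+\epsilon\end{pmatrix},\qquad \det E=gd.
\]
Let $Q_0$ be the open unit square together with its vertex $(0,1)$, and let $Q_1$ be $Q_0$ together with the vertex $(1,0)$. We claim that, as multisets,
\begin{equation}\label{eq:square}
\Sp(G)=\{u_1+u_2 : u\in Q_\epsilon,\ Eu\in\Z^2\}.
\end{equation}
If $Eu=(i,j)\in\Z^2$, then
\[
i=gau_1+(u_1+u_2),\qquad j=gbu_2+\epsilon(u_1+u_2),\qquad \frac{ib+ja}{d}=u_1+u_2.
\]
When $u_1+u_2<1$, we have $i,j\geq 1$ if and only if $u_1,u_2>0$. So \eqref{eq:low} proves the claim below $1$, and the involution $u\mapsto(1,1)-u$ proves it above $1$. On the line $u_1+u_2=1$, the vector $Eu$ is integral exactly when $gu_1\in\Z$, since $a$ and $b$ are coprime. This gives $g+\epsilon=m$ points of $Q_\epsilon$, and \eqref{eq:square} follows.

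Let $E(t)$ be the block diagonal matrix formed by the matrices $E$ of the blocks of $f_t$, and let $Q=Q_{\epsilon_1}\times\cdots\times Q_{\epsilon_l}$. Define
\[
S(t)=\sum_{\alpha\in\Sp(F)}\ \sum_{\substack{u\in Q\\ E(t)u\in\Z^{2l}}}\sgn\sin\pi(\alpha+u_1+\cdots+u_{2l}).
\]
By \eqref{eq:spectrum}, \eqref{eq:Steenbrink} and \eqref{eq:square}, we have $S(t)=\sigma(f_t)$ whenever $f_t$ is admissible, including at $t=0$. For each $\alpha$, the level sets of the summand in $Q$ are rational polyhedral sets independent of $t$. By Lemma~\ref{lemma:stretch}(2) and Lemma~\ref{lemma:count}, $S(t)$ is a quasi-polynomial for all $t\geq 0$. On the nonnegative multiples of a period, $S(t)-S(0)$ is then a rational polynomial without constant term. This proves \eqref{eq:congruence}.
\end{proof}

\section{Sasaki--Einstein metrics via log Fano pairs}\label{section:criteria}

We recall the results that turn the existence of a Sasaki--Einstein metric on a link into an inequality for divisors.

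Let $(Y,B)$ be a log Fano pair, that is, a projective Kawamata log terminal pair with $B\geq 0$ and $-(K_Y+B)$ ample. For a prime divisor $E$ on a birational model $\varphi\colon\widetilde{Y}\to Y$, write $A_B(E)$ for its log discrepancy. For an ample $\Q$-divisor $D$, put
\[
S_D(E)=\frac{1}{\vol(D)}\int_0^\infty\vol(\varphi^*D-uE)\,du,\qquad
\delta(Y,B)=\inf_E\frac{A_B(E)}{S_{-(K_Y+B)}(E)}.
\]
We have $S_{cD}=cS_D$ for rational $c>0$. When $Y$ is $\Q$-factorial, $A_B(E)$ is an affine and nonincreasing function of $B$.

\begin{theorem}[{\cite{FO18}, \cite{BJ20}; see \cite[\S~2.2]{LZ22} for pairs}]\label{theorem:delta}
A log Fano pair is K-semistable if and only if $\delta\geq 1$. If $\delta>1$, it is uniformly K-stable, and hence K-polystable.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.2]{LZ22}}]\label{theorem:cover}
Let $\phi\colon(Y',B')\to(Y,B)$ be a finite surjective morphism of log Fano pairs with $K_{Y'}+B'=\phi^*(K_Y+B)$. Then one pair is K-semistable if and only if the other is. If $\phi$ is the quotient by a finite group of automorphisms of $(Y',B')$, the same holds for K-polystability.
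\end{theorem}

Let $f$ and $\widehat{X}$ be as at the beginning of Section~\ref{section:links}, and let $X=(\widehat{X}\setminus\{0\})/\C^*$. The \emph{branch divisor} of this quotient is $\Delta_X=\sum(1-1/m_\Pi)\Pi$, where $m_\Pi$ is the multiplicity of the pull-back of the prime divisor $\Pi\subset X$ to $\widehat{X}\setminus\{0\}$. If $\sum q_i>1$, then $(X,\Delta_X)$ is a log Fano pair.

\begin{theorem}[{\cite[Theorem~1.1]{CS19}, \cite[(3.18)]{GMSY07}; see \cite[\S\S~2.3--2.4]{LST25}}]\label{theorem:SE}
If $\sum q_i>1$ and $(X,\Delta_X)$ is K-polystable, then $L(f)$ admits a quasi-regular Sasaki--Einstein metric. Its volume is
\[
\frac{(q_0+\cdots+q_n-1)^n}{n^n\,q_0\cdots q_n}\cdot\mathrm{Vol}(S^{2n-1}).
\]
\end{theorem}

\section{K-stability of the weighted Fano hypersurfaces}\label{section:K}

In this section we prove one criterion that covers all our polynomials. As in \cite{LST25} and \cite{JKPW}, we pass to a finite quotient. There we compare the boundary with a convex combination of toric boundaries and one log canonical boundary. Interpolating boundaries is a standard device (see \cite{De16}, \cite{ADL24}). Here the toric boundaries belong to different torus actions on the same space.

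\begin{theorem}\label{theorem:K}
Let $n\geq 3$ and $1\leq r<n$, and let $p_0,\ldots,p_r\geq 2$ be integers with $\sum 1/p_i=1$. Let $G(y_1,\ldots,y_{n-r})$ be a quasi-homogeneous polynomial with an isolated critical point at the origin and normalized weights $q_1,\ldots,q_{n-r}$. Put $q=\min q_j$ and $I=\sum q_j$. Suppose that
\begin{equation}\label{eq:criterion}
q\leq\min_i\frac{1}{p_i}\qquad\text{and}\qquad I<\frac{nq}{1+rq}.
\end{equation}
Then the log Fano pair $(X,\Delta_X)$ of $f=x_0^{p_0}+\cdots+x_r^{p_r}+G$ is K-polystable.
\end{theorem}

\begin{proof}
The substitution $u_i=x_i^{p_i}$ presents
\[
Z=\{u_0+\cdots+u_r+G(y)=0\}
\]
as the quotient of $\widehat{X}$ by a finite group commuting with $\C^*$. For each $i$, the functions $u_s$ $(s\neq i)$ and $y_1,\ldots,y_{n-r}$ are homogeneous coordinates that identify $Z$ with $\C^n$. Thus $\PP=(Z\setminus\{0\})/\C^*$ is a weighted projective space, and each $i$ gives it a toric structure.

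Let $\Delta_\PP$ be the branch divisor of $Z\setminus\{0\}\to\PP$. Let $D_i$ and $H_j$ be the $\Q$-divisors on $\PP$ that pull back to $\{u_i=0\}$ and $\{y_j=0\}$. With $D=D_0$, we have $D_i\sim_\Q D$ and $H_j\sim_\Q q_jD$. The reduced boundary of the $i$-th toric structure is
\[
\Delta_\PP+\sum_{s\neq i}D_s+\sum_jH_j,
\]
so $-(K_\PP+\Delta_\PP)\sim_\Q(r+I)D$. Put
\[
B=\Delta_\PP+\sum_{i=0}^r\left(1-\frac{1}{p_i}\right)D_i,\qquad\text{so that}\qquad -(K_\PP+B)\sim_\Q ID.
\]
By the ramification formula, $K_X+\Delta_X$ is the pull-back of $K_\PP+B$ under the finite quotient map $X\to\PP$. In particular, $(\PP,B)$ is a log Fano pair (\cite[Proposition~5.20]{KM98}). By Theorems~\ref{theorem:delta} and~\ref{theorem:cover}, it suffices to show that $\delta(\PP,B)>1$.

First, for $0\leq i\leq r$, consider the effective toric boundary
\[
B_i=\Delta_\PP+(1-q)\sum_{s\neq i}D_s+\sum_j\left(1-\frac{q}{q_j}\right)H_j.
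\]
It satisfies $-(K_\PP+B_i)\sim_\Q nqD$. Choose a positive integer $N$ such that all $N/q_j$ are integers. The functions $u_s^N$ $(s\neq i)$ and $y_j^{N/q_j}$ define a finite toric morphism $\PP\to\PP^{n-1}$. Under it, $K_\PP+B_i$ is the pull-back of $K_{\PP^{n-1}}+(1-\gamma)\Theta$, where $\gamma=q/N$ and $\Theta$ is the union of the coordinate hyperplanes. Since $\PP^{n-1}$ is K-semistable and $(\PP^{n-1},\Theta)$ is log canonical,
\[
A_{(1-\gamma)\Theta}=\gamma A_0+(1-\gamma)A_\Theta\geq\gamma S_{-K_{\PP^{n-1}}}=S_{-(K_{\PP^{n-1}}+(1-\gamma)\Theta)}.
\]
So $(\PP^{n-1},(1-\gamma)\Theta)$ is K-semistable, and by Theorem~\ref{theorem:cover} so is $(\PP,B_i)$. Hence every prime divisor $E$ over $\PP$ satisfies
\begin{equation}\label{eq:toric}
A_{B_i}(E)\geq nq\,S_D(E).
\end{equation}

Next, consider $B_\infty=\Delta_\PP+D_0+\cdots+D_r$. The divisor $\{u_0\cdots u_r=0\}$ has simple normal crossings on $Z\setminus\{0\}$. Indeed, at a point where some $u_i\neq 0$, the other $u_s$ are part of a coordinate system. At a point where all $u_i$ vanish, we have $y\neq 0$ and hence $dG\neq 0$, so $du_0,\ldots,du_r$ are independent on $Z$. The divisor is $\C^*$-invariant, so it also has simple normal crossings in the orbifold charts of $(\PP,\Delta_\PP)$, which are slices to the orbits. By \cite[Proposition~5.20]{KM98}, the pair $(\PP,B_\infty)$ is log canonical:
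\begin{equation}\label{eq:lc}
A_{B_\infty}(E)\geq 0.
\end{equation}

Finally, put
\[
\lambda=\frac{1}{1+rq},\qquad\lambda_i=\frac{1}{1-q}\left(\frac{1}{p_i}-q\lambda\right).
\]
The $\lambda_i$ are positive by \eqref{eq:criterion}, and $\sum\lambda_i=\frac{1-(r+1)q\lambda}{1-q}=\lambda$. In the convex combination
\[
B'=\sum_{i=0}^r\lambda_iB_i+(1-\lambda)B_\infty,
\]
the divisor $\Delta_\PP$ has coefficient $1$, each $H_j$ has a nonnegative coefficient, and $D_i$ has coefficient
\[
(1-q)(\lambda-\lambda_i)+1-\lambda=1-\frac{1}{p_i}.
\]
Thus $B'\geq B$. By \eqref{eq:toric} and \eqref{eq:lc},
\[
A_B(E)\geq A_{B'}(E)\geq\lambda nq\,S_D(E)=\frac{nq}{(1+rq)I}\,S_{-(K_\PP+B)}(E).
\]
Now \eqref{eq:criterion} gives $\delta(\PP,B)>1$.
\end{proof}

\begin{corollary}\label{corollary:SE}
Let $f_t$ be a stretching of an admissible polynomial. For sufficiently divisible $t$, the link $L(f_t)$ admits a quasi-regular Sasaki--Einstein metric. The volumes of these metrics tend to zero as $t\to\infty$.
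\end{corollary}

\begin{proof}
Apply Theorem~\ref{theorem:K}, taking for $G$ the sum of the blocks of $f_t$. As $t\to\infty$, its $2l$ normalized weights satisfy
\[
\frac{b_i(t)}{d_i(t)}\sim\frac{1}{g_ia_i't},\qquad\frac{a_i(t)}{d_i(t)}\sim\frac{1}{g_ib_i't}.
\]
So $q\to 0$, and by Lemma~\ref{lemma:stretch}(1) the ratio $I/q$ tends to a limit smaller than $2l\cdot\frac{n}{2l}=n$. Hence \eqref{eq:criterion} holds for large $t$, and Theorem~\ref{theorem:SE} provides the metric. Its volume is a constant multiple of $I^n/\prod q_j$, which is $O(t^{2l-n})=O(t^{-r})$.
\end{proof}

\section{Proof of Main Theorem}

The implication (3)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(2) follows from Theorem~\ref{theorem:ob} with $p=n-1$.

Assume (2), and put $k=b_{n-1}(M)$. If $k=0$, then $M\in bP_{2n}$ and Theorem~\ref{theorem:LST} applies. Let $k>0$. We claim that there is a stretching $f_t$ such that $L(f_t)\cong M$ for infinitely many of the values of $t$ allowed in Corollary~\ref{corollary:SE}. We go through the cases of Theorem~\ref{theorem:Wall}.

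If $n$ is even, then $k=2m$ and $M\cong\Sigma\#M_{2m}$ with $\Sigma\in bP_{2n}$, so Proposition~\ref{proposition:even} gives the claim. If $n$ is odd and $M\cong T\#M_{k-1}$, then Proposition~\ref{proposition:odd}(1) gives it. This includes every $M$ for $n=3,7$. In the remaining case, $n\neq 3,7$ is odd and $M$ is $M_k$ or $\Sigma_K\#M_k$. For each sufficiently divisible $t$, one of the two links in Proposition~\ref{proposition:odd}(2) is then $M$, so one of the two stretchings yields $M$ infinitely often.

The claim and Corollary~\ref{corollary:SE} give (3). \qed

\begin{proof}[Proof of Corollary~\ref{corollary:classification}]
Let $n\geq 4$ be even, and let $M$ be a closed $(n-2)$-connected Sasakian $(2n-1)$-manifold with torsion-free homology. We show that $M\cong\Sigma\#M_{2m}$ for some $m\geq 0$ and some homotopy sphere $\Sigma$.

Let $\eta$ be the contact form. The bundle $\mathcal{D}=\ker\eta$ is complex, and $TM=\mathcal{D}\oplus\R$. The transverse K\"ahler structure represents the real Chern class $c_{n/2}(\mathcal{D})$ by a closed basic $n$-form. The transverse complex dimension is $n-1$. By the transverse hard Lefschetz theorem (\cite{EK90}, \cite[\S~7.2]{BG08}), multiplication by $d\eta$ maps basic cohomology of degree $n-2$ onto basic cohomology of degree $n$. So our form is cohomologous to $d\eta\wedge\beta=d(\eta\wedge\beta)$ for a closed basic form $\beta$, and it is exact on $M$. Since $\HH^n(M,\Z)$ is torsion-free, $c_{n/2}(\mathcal{D})=0$.

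The reduced cohomology of $M$ lies in degrees $n-1$, $n$ and $2n-1$, and $\pi_i(BU)=0$ for odd $i$. Hence the only obstruction to a stable trivialization of $\mathcal{D}$ is a class $o\in\HH^n(M,\Z)$. It satisfies $(n/2-1)!\,o=\pm c_{n/2}(\mathcal{D})$, so it vanishes. Thus $M$ is stably parallelizable. By \cite[Theorem~6.6]{KM63}, it is framed cobordant to a homotopy sphere $\Sigma'$, and then $M\#(-\Sigma')$ bounds a parallelizable manifold. Theorems~\ref{theorem:Wall}(1) and~\ref{theorem:ob} now give $M\cong\Sigma\#M_{2m}$. In particular, $M$ is homeomorphic to $M_{2m}$.

Conversely, by the Main Theorem, $\Sigma\#M_{2m}$ admits Sasaki--Einstein metrics for every $\Sigma\in bP_{2n}$. In dimensions $7$ and $11$, every homotopy sphere lies in $bP_{2n}$ (\cite{KM63}).
\end{proof}

\end{document}
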